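# Exponential ergodicity and absence of aliasing for SDEs driven by fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider dissipative SDEs in $\mathbb R^d$ with additive fractional noise. If $H\ne\frac12$, the law of the stationary solution sampled at any fixed step determines the Hurst parameter, the noise covariance and the whole drift. The proof extends to nonlinear systems Tsai's method of reading a model off its fractional singularity. It requires exponential loss of memory, which we also prove. This improves Hairer's algebraic rate of convergence to an exponential one under his hypotheses, and rules out a transition to subexponential rates that Li and Sieber asked about.

## 1. Results

Let $B$ be a two-sided $d$-dimensional fractional Brownian motion with Hurst parameter $H\in(0,1)$. Consider
$$dX_t=b(X_t)\,dt+\sigma\,dB_t. \tag{1}$$
A *model* is a triple $(H,\sigma,b)$, with $\sigma$ an invertible matrix and $b$ locally Lipschitz, such that for some positive constants:

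- **(A1)** $\langle b(x)-b(y),x-y\rangle\le\min\{\beta-\kappa|x-y|^2,\ \ell|x-y|^2\}$;
- **(A2)** $|b(x)|\le C(1+|x|)^N$, where $N\ge1$;
- **(A3)** if $H>\frac12$, then $b$ is globally Lipschitz.

Hairer's hypotheses [3] imply these. They allow non-gradient drifts and arbitrarily deep multiple wells.

A random variable is *admissible at time $s$* if it is conditionally independent of $B$ given $\mathcal F_s=\sigma(B_r-B_s:r\le s)$. Equivalently, it can be realised as a function of these increments and an independent variable. This is Hairer's notion of a generalised initial condition. A *stationary solution* solves (1) on $\mathbb R$, has $X_0$ admissible at time $0$, and is such that the law of $(X_{t+\cdot},B_{t+\cdot}-B_t)$ does not depend on $t$.

**Theorem A (exponential ergodicity).** Every model has a stationary solution $X$, unique in law, with moments of all orders. There are $c,C>0$ such that the solution $X^\xi$ started from any admissible $\xi$ at time $0$ satisfies
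$$\big\|\mathcal L\big((X^\xi_{T+t})_{t\ge0}\big)-\mathcal L\big((X_t)_{t\ge0}\big)\big\|_{TV}\le C(1+E|\xi|)\,e^{-cT}.$$
If $p\geq1$ and $E|\xi|^p<\infty$, the $p$-Wasserstein distance between $\mathcal L(X^\xi_T)$ and $\mathcal L(X_0)$ also decays exponentially.

**Theorem B (no aliasing).** Let $h>0$. Let $X,\tilde X$ be the stationary solutions of two models $(H,\sigma,b)$ and $(\tilde H,\tilde\sigma,\tilde b)$, with $H\ne\frac12$. If $(X_{kh})_{k\in\mathbb Z}$ and $(\tilde X_{kh})_{k\in\mathbb Z}$ have the same law, then
$$H=\tilde H,\qquad \sigma\sigma^\top=\tilde\sigma\tilde\sigma^\top,\qquad b=\tilde b.$$

Section 7 deduces a strongly consistent nonparametric estimator of the whole model from one trajectory sampled at a fixed step.

Theorem B fails at $H=\frac12$. In the plane, with $\sigma=I$, the drifts $-x+\omega x^\perp$ with $\omega\in(2\pi/h)\mathbb Z$ all give the same sampled law. This is the classical aliasing problem [8].

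### Previous results

*Convergence rates.* In this generality the best rate I know of is Hairer's [3]. It is $T^{-\gamma}$ for any $\gamma<\frac18$ if $H>\frac14$, and for any $\gamma<H(1-2H)$ otherwise. Panloup and Richard [4] obtained $\exp(-cT^\gamma)$, $\gamma<\frac23(1-H)$, for drifts with no expanding region.

Li and Sieber [5, Theorem 1.3] obtained exponential rates for Lipschitz drifts that contract outside a ball and whose expansion rate is below a threshold. They left open whether the rates become subexponential beyond some finite threshold. Such drifts satisfy (A1)–(A3) whatever the expansion rate [5, §2.2], so Theorem A shows that they do not. Our prefactor is a moment of $\xi$, whereas theirs is a distance between initial conditions.

For recent work, see [9] on singular drifts and [10] on bounded mixing noises. The latter class excludes fractional noise.

*Identifiability at a fixed step.* Tsai and Chan [2] ($H>\frac12$) and Tsai [1] ($H\neq\frac12$) proved it for scalar linear CARFIMA processes. For (1), the estimation theories of Panloup, Tindel and Varvenne [6] and of Haress and Richard [7] *assume* that finitely many lags identify a finite-dimensional parameter. They verify this for fractional Ornstein–Uhlenbeck processes and small perturbations of them, with restrictions on the step or on the unknown parameters. Theorem B uses all lags. It needs no parametric form, contractivity, reversibility or smallness.

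### Method

Tsai's idea is that, in the aliased spectral density, only the unaliased term carries the singular factor $|\omega|^{1-2H}$ at the origin. All Taylor coefficients of the squared transfer function can therefore be read from the samples, and analyticity gives the rest.

We replace the transfer function by the hierarchy of nonlinear response functions. Their Taylor coefficients appear in the power-law tails of sampled correlations (Section 5). The non-integer exponent lets us separate them (Section 6). Their analyticity (Section 4) comes from the coupling that proves Theorem A (Section 3).

## 2. Preliminaries

Equation (1) makes sense with any continuous driving path $w$ in place of $B$. By (A1), there is $M$ with
$$\langle b(x)-b(y),x-y\rangle\le M|x-y|-\kappa|x-y|^2.$$
Put $D=M/\kappa$. Let $\rho$ be the difference of two solutions driven by $w$ and $w'$, where $f=\sigma(w-w')$ is $C^1$. Differentiating $|\rho|$ gives
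$$|\rho_t|\le D+e^{-\kappa(t-s)}|\rho_s|+\int_s^te^{-\kappa(t-u)}|\dot f_u|\,du, \tag{2}$$
$$|\rho_t|\le e^{\ell(t-s)}\Big(|\rho_s|+\int_s^t|\dot f_u|\,du\Big). \tag{3}$$
For a single solution $Y$, differentiating $|Y_t-\sigma(w_t-w_s)|$ gives, for $s\le t\le s+\tau$,
$$|Y_t|\le e^{-\kappa(t-s)}|Y_s|+C_\tau\Big(1+\sup_{[s,s+\tau]}|w-w_s|\Big)^N. \tag{4}$$
So solutions are global and depend continuously on the initial point and on $w$.

Write $Jv(t)=\int_0^tv$. Iterating (4) shows that solutions started at $0$ and driven by $B+Jv$, with $|v|\le1$, have all moments bounded uniformly in time and in $v$.

Fractional noise has spectral density proportional to $|\omega|^{1-2H}$. Hence the Cameron–Martin space $\mathcal H$ of $B$ is the completion of $J(C_c^\infty)$ in the norm
$$\|Jv\|_{\mathcal H}^2=c_H\int|\omega|^{2H-1}|\hat v(\omega)|^2\,d\omega. \tag{5}$$
Let $\mathcal H_L$ be the Cameron–Martin space of $B|_{[-L,L]}$, for $L\ge1$. The integral in (5) is at most $C(\|v\|_{L^1}^2+\|v'\|_{L^2}^2)$. Extending $v$ and cutting it off gives
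$$\|Jv\|_{\mathcal H_L}\le CL\,\|v\|_{C^1[-L,L]}. \tag{6}$$

We use three standard facts about the multiple Wiener integrals $I_q$ of a Gaussian process [12]. First, $\|I_q(f)\|_2\le\sqrt{q!}\,\|f\|$. Second, the variables $I_q(u^{\otimes q})$, with $q\geq0$ and $u$ in a dense subspace of the Cameron–Martin space, are total in $L^2$. Third, for $\Psi\in L^2$, the Cameron–Martin formula gives
$$\partial_{a_1}\cdots\partial_{a_q}E\,\Psi\Big(B+\sum a_ju_j\Big)\Big|_{a=0}=E\big[\Psi(B)\,I_q(u_1\otimes\cdots\otimes u_q)\big]. \tag{7}$$

Finally, put
$$\Delta=1-H,\qquad r(t)=H(2H-1)|t|^{-2\Delta}.$$
Increments of a coordinate of $B$ over separated intervals $I,I'$ have covariance $\int_I\int_{I'}r(s-t)\,dt\,ds$.

## 3. Exponential loss of memory

**Proposition 1.** There are $c,C>0$, depending only on the model, with the following property. Let $v$ be deterministic and continuous with $|v|\le1$, and let $(\xi,\xi',\zeta)$ be admissible at time $s$. Let $Y,Y'$ be the solutions driven by $B+Jv$ and started from $\xi,\xi'$ at time $s$. Then the laws of
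$$\big(\zeta,(Y_t,B_t-B_{s+T})_{t\ge s+T}\big)\quad\text{and}\quad\big(\zeta,(Y'_t,B_t-B_{s+T})_{t\ge s+T}\big)$$
differ in total variation by at most $Ce^{-cT}+P(|\xi|+|\xi'|>e^{cT})$.

We split independent pulses off the noise and condition on the entire remainder, including its future. This leaves a Markov chain, to which a Doeblin coupling applies. Deriving minorisation from finite-dimensional controllability is in the spirit of [11].

*Proof.* Take $s=0$. Set $R=D+3$ and $R'=D+1+4R$. Fix $\tau\ge3$ with
$$(R+R')e^{-\kappa(\tau-2)}\le1.$$
Let $\epsilon\in(0,1]$, to be chosen in Step 4. Let $\psi$ be smooth and supported in $[0,\tau]$, increasing from $0$ to $1$ on $[0,1]$, equal to $1$ on $[1,\tau-\epsilon]$, and decreasing afterwards. Put $\psi_k=\psi(\cdot-k\tau)$ for $k\ge0$. Call $[k\tau,(k+1)\tau]$ *block $k$*.

**Step 1: splitting the noise.** Work with one coordinate. Since $|\omega|^{2H+1}\le1+\omega^4$ and the $\psi_k$ do not overlap, (5) gives $\vartheta>0$ such that
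$$\Big\|\sum c_k\psi_k\Big\|_{\mathcal H}^2\le\vartheta^{-2}\sum c_k^2.$$
Any finite linear combination $\Lambda$ of point evaluations satisfies $\Lambda(u)^2\le\|u\|_{\mathcal H}^2\operatorname{Var}\Lambda(B)$. By duality,
$$\vartheta^2\sum_k\Lambda(\psi_k)^2\le\operatorname{Var}\Lambda(B).$$
Thus $E[B_sB_t]-\vartheta^2\sum_k\psi_k(s)\psi_k(t)$ is a covariance. Returning to $d$ coordinates, we may realise
$$B=\eta+\sum_{k\ge0}\psi_k\,\sigma^{-1}a_k,$$
where the $a_k$ are i.i.d. with law $\gamma=N(0,\vartheta^2\sigma\sigma^\top)$ and $\eta$ is an independent centred Gaussian process. The increments of $\eta$ have no larger variance than those of $B$, so $\eta$ can be taken continuous. Since $\eta=B$ on $(-\infty,0]$, admissibility makes $(a_k)$ independent of $(\eta,\xi,\xi',\zeta)$.

**Step 2: one block.** Fix $\eta$. Let $\Theta_k(x,a)$ be the position at the end of block $k$ of the solution that enters it at $x$, when $a_k=a$. Let $Z$ be this solution for $a=0$. Call $x$ *good for block $k$* if
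$$\epsilon\,|b(Z_t+e)-b(Z_t)|\le1\quad\text{for all $t$ in the block and all }|e|\le2R.$$

Suppose that $x$ is good, $|x-y|\le R'$ and $|a|\le R$. Let $\rho$ be the solution from $y$ with pulse $a$, minus $Z$. By (2), $|\rho|\le D+1$ at time $(k+1)\tau-\epsilon$, and $|\rho|\le2R$ from then to the end of the block. On that last interval the pulse changes $\rho$ by $-a$, and the drift changes it by at most $1$. Therefore
$$|\Theta_k(y,a)-\Theta_k(x,0)+a|\le D+2=R-1.$$
For $|z|\le1$, the continuous map $a\mapsto\Theta_k(y,a)-\Theta_k(x,0)+a-z$ sends the closed ball $\mathbb B_R$ into itself. By Brouwer's theorem it has a fixed point. Hence
$$\Theta_k(y,\mathbb B_R)\supset\Theta_k(x,0)+\mathbb B_1.$$

By (3), $\Theta_k(y,\cdot)$ is Lipschitz with constant $2e^{\ell\tau}$. So every Borel set $E\subset\Theta_k(x,0)+\mathbb B_1$ has a preimage in $\mathbb B_R$ of volume at least $(2e^{\ell\tau})^{-d}|E|$. The image of $\gamma|_{\mathbb B_R}$ under $\Theta_k(y,\cdot)$ therefore dominates $p_0$ times the uniform law on that unit ball. Here $p_0>0$ does not depend on $\eta,v,k,x,y$. The same holds with $y=x$.

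Glue the two copies of $\gamma|_{\mathbb B_R}$ over this common part of their images, couple their remainders independently, and set $a=a'$ outside $\mathbb B_R$. This gives a coupling $(a,a')$ of $\gamma$ with itself, measurable in $(x,y,\eta)$ by disintegration, such that
$$|a-a'|\le2R,\qquad P\big(\Theta_k(x,a)=\Theta_k(y,a')\big)\ge p_0.$$
By (2), the distance at the end of the block is always at most $D+1+4R=R'$.

**Step 3: the coupling.** We may assume $T\ge4\tau$. Put $n=\lfloor T/(2\tau)\rfloor$ and $\Omega_0=\{|\xi|+|\xi'|\le e^{\kappa\tau n}\}$. Drive $Y,Y'$ with the same $\eta$ and with pulses $a_k,a'_k$.

On $\Omega_0$, use Step 2 in each block $k\in[n,2n)$ for which $Y_{k\tau}$ is good and $Y_{k\tau}\ne Y'_{k\tau}$. In all other cases use one fresh pulse for both. By (2) and Step 2, on $\Omega_0$ we have $|Y_{k\tau}-Y'_{k\tau}|\le R'$ for all $k\ge n$, so the construction is legitimate.

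Each pulse sequence is i.i.d. with law $\gamma$ and independent of $(\eta,\xi,\xi',\zeta)$. So both marginal laws are correct. The two noises agree after time $2n\tau$. The probability that $\Omega_0$ holds, at least $n/2$ of these blocks are good, and $Y_{2n\tau}\ne Y'_{2n\tau}$ is at most $(1-p_0)^{n/2}$.

**Step 4: there are enough good blocks.** If $b$ is globally Lipschitz, choose $\epsilon$ with $2R\epsilon\operatorname{Lip}(b)\le1$. Then every point is good.

Otherwise $H\le\frac12$. Put
$$m_k=1+\sup_{\text{block }k}|B-B_{k\tau}|+\sup_{\text{block }k}|\eta-\eta_{k\tau}|.$$
By (4), $|Y_{(k+1)\tau}|^{1/N}\le e^{-\kappa\tau/N}|Y_{k\tau}|^{1/N}+Cm_k$. The pulse-free solution $Z^k$ from $Y_{k\tau}$ satisfies $\sup|Z^k|^{1/N}\le|Y_{k\tau}|^{1/N}+Cm_k$ on block $k$. Summing gives, on $\Omega_0$,
$$\sum_{k=n}^{2n-1}\sup|Z^k|^{1/N}\le C\sum_{k=0}^{2n-1}m_k.$$

The contribution of $B$ to $\sum m_k$ is the supremum of the Gaussian variables $\sum_k\langle e_k,B_{t_k}-B_{k\tau}\rangle$, over unit vectors $e_k$ and times $t_k$ in block $k$. This supremum has mean at most $Cn$. Each variable has variance at most $Cn$, because $r$ is integrable at infinity. Both bounds also hold for $\eta=E[B\mid\eta]$, by Jensen's inequality.

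The Borell–TIS inequality says that a centred Gaussian supremum with maximal variance $s^2$ exceeds its mean by $u$ with probability at most $e^{-u^2/(2s^2)}$. Hence $\sum m_k\le Cn$ outside an event of probability $2e^{-cn}$. When this holds on $\Omega_0$, at least $n/2$ of the blocks in $[n,2n)$ have $\sup|Z^k|\le K$, for a constant $K$.

No constant in this step depends on $\epsilon$ or $\vartheta$. We can therefore choose $\epsilon$ with $2\epsilon\sup_{|x|\le K+2R}|b(x)|\le1$, which makes these blocks good. ∎

**Proof of Theorem A.** Let $X^L$ solve (1) from $0$ at time $-L$. By Proposition 1 and the moment bounds, the laws of $(X^L_t,B_t)_{t\ge-m}$ are Cauchy in total variation as $L\to\infty$, for each $m>0$. Their limits define a shift-invariant solution $(X,B)$ with all moments.

For bounded measurable $g$ and integrable $\Xi=\Xi(B)$, approximating $\Xi$ by bounded functions of $B|_{[-m,\infty)}$ gives
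$$E[g(X^L_{s_1},\dots,X^L_{s_j})\,\Xi]\to E[g(X_{s_1},\dots,X_{s_j})\,\Xi]. \tag{8}$$
Applying this to $\Xi-E[\Xi\mid\mathcal F_0]$ shows that $X_0$ is admissible. Proposition 1 with $s\to-\infty$ gives uniqueness. With $s=0$ and $\xi'=X_0$, it gives the total variation bound, by Markov's inequality.

Finally, by (2) the coupling satisfies
$$|Y_T-Y'_T|\le e^{-\kappa T}|\xi-\xi'|+(D+R')\mathbf 1_{\{Y_T\ne Y'_T\}}.$$
This gives the Wasserstein bound. ∎

*Remark.* If $H>\frac12$ and (A3) is dropped, the variance in Step 4 is at most $Cn^{2H}$. The same proof then gives Theorem A with rate $\exp(-cT^{2-2H})$.

## 4. Response functions

An *observable* is $G=g(X_{s_1},\dots,X_{s_m})$, with $g$ continuous and of polynomial growth. Vector observables are treated componentwise. Write $G(t)$ for its shift by time $t$. For large $L$, let $G_L(w)$ be the same function of the solution driven by $w$ and started from $0$ at time $-L$. It depends only on $w|_{[-L,L]}$.

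Proposition 1, the moment bounds and the Cauchy–Schwarz inequality give
$$|EG_{L'}(B+Jv)-EG_L(B+Jv)|\le Ce^{-cL}\qquad(L'\ge L,\ |v|\le1). \tag{9}$$
For $q\ge0$, define the symmetric multilinear forms
$$\mathcal R^q_{G,L}(v_1,\dots,v_q)=\partial_{a_1}\cdots\partial_{a_q}EG_L\Big(B+\sum a_jJv_j\Big)\Big|_{a=0}.$$
Let $\mathcal V_\delta$ be the Banach space of $C^1$ functions $\mathbb R\to\mathbb R^d$ with norm $\sup_te^{-\delta|t|}(|v(t)|+|v'(t)|)$.

**Lemma 2.** For each $q$ there is $\delta>0$ such that $\mathcal R^q_{G,L}$ converges in norm, exponentially fast in $L$, to a bounded multilinear form $\mathcal R^q_G$ on $\mathcal V_\delta$.

*Proof.* Let $L\le L'\le L+1$ and $\|v\|_{C^1[-L',L']}\le1$. On $[-1,1]$ put $f(a)=E(G_{L'}-G_L)(B+aJv)$. Then $\|f\|_\infty\le Ce^{-cL}$ by (9). Apply (6) and (7) to the shifted functional, whose $L^2$ norm is uniformly bounded. This gives $\|f^{(2q)}\|_\infty\le CL^{2q}$. By the Landau–Kolmogorov inequality,
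$$|f^{(q)}(0)|\le C\big(\|f\|_\infty+\|f\|_\infty^{1/2}\|f^{(2q)}\|_\infty^{1/2}\big)\le CL^qe^{-cL/2}.$$
By homogeneity and polarisation, $\mathcal R^q_{G,L'}-\mathcal R^q_{G,L}$ has norm at most $CL^qe^{(q\delta-c/2)L}$ on $\mathcal V_\delta$. Choose $q\delta<c/2$ and sum over unit steps. ∎

Extend these forms complex-multilinearly. For vectors $e_j$, the function
$$(z_1,\dots,z_q)\mapsto\mathcal R_G^q(e^{z_1t}e_1,\dots,e^{z_qt}e_q)$$
is holomorphic for $|\operatorname{Re}z_j|<\delta$. Its Taylor coefficients at $0$ are values of $\mathcal R_G^q$ on monomials. Also, Fourier inversion writes any $v\in C_c^\infty$ as a Bochner integral in $\mathcal V_\delta$ of the functions $e^{i\omega t}\hat v(\omega)$. Consequently,
$$\text{the values of }\mathcal R^q_G\text{ on polynomials determine its values on }C_c^\infty. \tag{10}$$

Define the transfer matrix by $\chi_G(z)e=\mathcal R_G^1(e^{zt}e)$. Write $\chi_f$ when $G=f(X_0)$.

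**Lemma 3.** The function $\chi_f$ extends holomorphically to $\operatorname{Re}z>-\delta$, with $|\chi_f(z)|\le C(1+|z|)$. Moreover, $Eb(X_0)=0$ and, near $z=0$,
$$z\chi_{\mathrm{id}}(z)=\chi_b(z)+\sigma. \tag{11}$$

*Proof.* The response of $f(X_0)$ depends only on $v|_{(-\infty,0]}$. So we may replace $e^{zt}$ by $1+zt$ for $t>0$. The resulting function is holomorphic in $\operatorname{Re}z>-\delta$ with values in $\mathcal V_\delta$, and has norm at most $C(1+|z|)$.

Taking expectations in (1) gives $Eb(X_0)=0$. For (11), integrate the forced equation over $[-1,0]$, take expectations, differentiate in the forcing and let $L\to\infty$. By time translation, the transfer matrix of $f(X_s)$ is $e^{zs}\chi_f(z)$, and the convergence is uniform in $s\in[-1,0]$. Hence
$$(1-e^{-z})\chi_{\mathrm{id}}(z)=\big(\chi_b(z)+\sigma\big)\int_{-1}^0e^{zs}\,ds,$$
which is (11). ∎

## 5. Correlations at large separation

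Introduce variables $x_0,x_1,\dots\in\mathbb R^d$, and give the components of $x_k$ the *weight* $\Delta+k$. Only finitely many monomials lie below any given weight. With $v_x(t)=\sum_kx_kt^k/k!$, define the formal series
$$S_G(x)=\sum_{q\ge0}\frac1{q!}\,\mathcal R^q_G(v_x,\dots,v_x).$$
For times $t_1<\dots<t_n$ and a matrix kernel $\Gamma$, define the bracket
$$\langle S_1,\dots,S_n\rangle_\Gamma=\exp\Big(\sum_{i<j}\sum_{k,l}\nabla_{x^i_k}^\top\big[\partial_{t_i}^k\partial_{t_j}^l\Gamma(t_i-t_j)\big]\nabla_{x^j_l}\Big)\prod_iS_i(x^i)\Big|_{x=0}.$$
This is the sum over all Wick pairings with no pair inside a single factor. For $\Gamma=rI$, monomials of total weight $w$ contribute a function of $(t_i)$ that is homogeneous of degree $-w$.

**Proposition 4.** For observables $G_i$ and integers $t_1<\dots<t_n$,
$$E\prod_iG_i(\lambda t_i)\sim\langle S_{G_1},\dots,S_{G_n}\rangle_{rI}(\lambda t_1,\dots,\lambda t_n)\qquad(\lambda\to\infty).$$
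That is, for every $W$, keeping the terms of weight at most $W$ leaves an error $o(\lambda^{-W})$.

*Proof.* Put $L=(\log\lambda)^2$, so that $e^{-cL}$ is smaller than every power of $\lambda^{-1}$. Let $B^i=B_{\lambda t_i+\cdot}-B_{\lambda t_i}$ on $[-L,L]$.

*Localisation.* First replace $X$ by a solution started from $0$ in the arbitrarily remote past. Then replace $G_i(\lambda t_i)$ by $G_{i,L}(B^i)$, in the order $i=n,\dots,1$. At step $i$, use Proposition 1 with $s=\lambda t_i-L$, $T=L/2$, $\xi'=0$, and $\zeta$ the product of the earlier factors. The later factors are already functions of increments of $B$ after $s+T$. By the moment bounds and Cauchy–Schwarz,
$$E\prod_iG_i(\lambda t_i)=E\Psi(B^1,\dots,B^n)+O(e^{-cL}),\qquad\Psi=\bigotimes_iG_{i,L}.$$

*Cross-covariances.* Let $p^i_{a,k}$ be $J(e_at^k/k!)$, placed in the $i$th summand of $\mathcal H_L^{\oplus n}$. Here $(e_a)$ is the standard basis. Taylor expansion of $r$ shows that the cross-covariances of the $B^i$ are given by the symmetric tensor $K=\sum_mK_m$, where
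$$K_m=\sum_{i\ne j}\sum_{k+l=m}\sum_a(-1)^l\,r^{(m)}(\lambda t_i-\lambda t_j)\;p^i_{a,k}\otimes p^j_{a,l}.$$
We have $|r^{(m)}(t)|\le(m+1)!\,|t|^{-2\Delta-m}$. Together with (6), this gives, for any $\varepsilon>0$, all large $\lambda$ and all $m$,
$$\|K_m\|\le CL^2(m+1)^3(2L)^m\lambda^{-2\Delta-m}\le\lambda^{-(1-\varepsilon)(2\Delta+m)}. \tag{12}$$
In particular $\|K\|<1$ for large $\lambda$.

*The density.* Let $P_0$ be the law under which the $B^i$ are independent. The true law has $P_0$-density
$$\varrho=\sum_{j\ge0}\frac{I_{2j}(K^{\otimes j})}{2^jj!}.$$
Indeed, the $j$th term has $L^2$ norm at most $\|K\|^j$, so the series converges. Furthermore,
$$E_0[e^{iI_1(u)}\varrho]=\exp\big(-\tfrac12\|u\|^2-\tfrac12\langle K,u\otimes u\rangle\big).$$
When $I_1(u)$ is a linear combination of point evaluations, this is the required characteristic function.

*Expansion.* Expand $E_0[\Psi\varrho]$ into the terms $K_{m_1}\otimes\dots\otimes K_{m_j}$. Such a term has weight $w=\sum_\nu(2\Delta+m_\nu)$ and, by (12), size at most $C\lambda^{-(1-\varepsilon)w}$. Let $W'$ be the least possible weight above $W$. The sum of $\lambda^{-\varepsilon w}$ over all terms is bounded for large $\lambda$. So the terms of weight above $W$ sum to $O(\lambda^{-(1-2\varepsilon)W'})$, which is $o(\lambda^{-W})$ for small $\varepsilon$.

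By (7) and independence under $P_0$, the finitely many remaining terms are those of the bracket, with $\mathcal R_{G_i,L}$ in place of $\mathcal R_{G_i}$. By Lemma 2, passing to the limit forms costs $O(e^{-cL})$. ∎

## 6. Proof of Theorem B

Tildes refer to the second model. Call an observable *sampled* if all its times lie in $h\mathbb Z$. For sampled observables and $\lambda\in h\mathbb N$, the left side in Proposition 4 is the same in both models.

### Step 1: the Hurst parameter

Use the observable $F=b(X_0)$, with the same function $b$, in both models. It is centred. Put
$$A(z)=\chi_F(z)=\sum_jA_jz^j,\qquad\tilde A(z)=\tilde\chi_F(z).$$
By (11), $A_0=-\sigma$. Proposition 4 gives
$$E[F(0)F(\lambda)^\top]=\sigma\sigma^\top r(\lambda)+o(\lambda^{-2\Delta}),$$
and $r\neq0$ because $H\ne\frac12$. In the second model this correlation is $O(\lambda^{-2\tilde\Delta})$, and it decays faster than every power if $\tilde H=\frac12$. So $\tilde H\ne\frac12$ and $\tilde H\ge H$.

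Exchanging the models gives $H=\tilde H$. Then $\tilde A_0\tilde A_0^\top=\sigma\sigma^\top$, so $\tilde A_0$ is invertible.

By uniqueness of asymptotic expansions, the brackets of sampled observables agree in the two models, in each degree of homogeneity, at all increasing integer times. By homogeneity and continuity, they agree at all increasing real times.

### Step 2: normalisation

In the first model, change variables to $y_k=\sum_jA_jx_{k+j}$, that is, $v_y=A(\partial_t)v_x$. This substitution and its inverse preserve degree and do not lower weight, so they act on formal series. By the chain rule, the kernel $rI$ becomes
$$\Gamma=\sum_mV_mr^{(m)},\qquad\text{where}\quad\sum_mV_mz^m=A(z)A(-z)^\top.$$
Do the same in the second model, using $\tilde A$. Regard all series as series in $y$. Then $V_0=\tilde V_0=\sigma\sigma^\top$, and both $S_F$ and $\tilde S_F$ equal $y_0$ plus terms of degree at least $2$.

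### Step 3: separating the singularities

We claim that $\Gamma=\tilde\Gamma$, and that $S_G=\tilde S_G$ for every sampled $G$.

We start with a calculation. Let $P$ be a polynomial with no monomial of degree below $q$. Place $P$ at time $t_i$, and place linear factors $(y_0)_{a_j}$ at $q$ other times $t_j$. With kernel $V_0r$, every linear factor must pair with $P$. The bracket is therefore
$$\sum_{(k_j)}\Big[\prod_{j\ne i}(V_0\nabla_{y_{k_j}})_{a_j}\Big]P(0)\prod_{j\ne i}r^{(k_j)}(t_i-t_j)
=\prod_{j\ne i}|t_i-t_j|^{-2\Delta}\;Q\Big(\big(\tfrac1{t_i-t_j}\big)_{j\ne i}\Big), \tag{13}$$
where $Q$ is a polynomial. The matrix $V_0$ is invertible, and $r^{(k)}(t)=c_k|t|^{-2\Delta}t^{-k}$ with $c_k\ne0$. So if $P$ has a monomial of degree $q$, then $Q\ne0$ for some choice of the indices $a_j$.

Assign *excess* $m$ to $V_m$, and excess $w-\Delta$ to the part of $S_F$ of weight $w$. In a bracket of $n$ components of $S_F$, terms of total excess $e$ are homogeneous of degree $-n\Delta-e$. The ingredients of excess zero are $V_0$ and $y_0$.

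Suppose $(\Gamma,S_F)\ne(\tilde\Gamma,\tilde S_F)$, and let $e>0$ be the least excess at which they differ. Let $P$ be the part of $S_F-\tilde S_F$ of excess $e$. Subtract the two brackets in degree $-n\Delta-e$. All terms cancel except those with one ingredient of excess $e$ and all others of excess zero.

For $n=2$, $P$ contributes nothing, since its monomials have degree at least $2$. Thus the kernels do not differ at excess $e$, and so $P\ne0$.

Let $q\ge2$ be the least degree occurring in $P$, and take $n=q+1$. For any indices $a_1,\dots,a_n$ we obtain
$$W_1+\dots+W_n=0,$$
where $W_i$ is (13) with the component $P_{a_i}$ at time $t_i$. Choose the indices so that $W_1\not\equiv0$.

Continue this identity analytically in $\{t\in\mathbb C^n:t_i\ne t_j\text{ for }i\neq j\}$. Use a loop that winds once around the hyperplane $t_i=t_j$ and around none of the others. By (13), this multiplies $W_i$ and $W_j$ by $\exp(-4\pi\sqrt{-1}\,\Delta)$ and fixes the other terms. Since $H\ne\frac12$, the number $2\Delta$ is not an integer, so this factor is not $1$.

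Hence $W_i+W_j=0$ for all $i\ne j$. As $n\ge3$, every $W_i$ vanishes, a contradiction. Therefore $\Gamma=\tilde\Gamma$ and $S_F=\tilde S_F$.

Now suppose $S_G\ne\tilde S_G$. Let $P$ be the part of lowest weight of the difference, and let $q\ge0$ be its least degree. The bracket of $S_G-\tilde S_G$ with any $q$ components of $S_F$ vanishes. Its leading term is (13), which is nonzero for suitable components. This contradiction proves the claim.

Return to the original variables and put $U=\tilde A^{-1}A$. This is holomorphic near $0$, with real Taylor coefficients. The claim says that
$$U(z)U(-z)^\top=I,\qquad\mathcal R_G^q(p_1,\dots,p_q)=\tilde{\mathcal R}_G^q\big(U(\partial_t)p_1,\dots,U(\partial_t)p_q\big) \tag{14}$$
for all sampled $G$ and all polynomials $p_j$.

### Step 4: $U$ is constant

By (14), $\chi_G=\tilde\chi_GU$ near $0$. Combining this with (11) for both models gives
$$\tilde\sigma U=\sigma+\chi_{b-\tilde b},\qquad\sigma U^{-1}=\tilde\sigma+\tilde\chi_{\tilde b-b}.$$
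By Lemma 3, both $U$ and $U^{-1}$ extend to $\operatorname{Re}z>-\delta$ with at most linear growth. The identity $U(z)=(U^{-1}(-z))^\top$ then extends $U$ to an entire function of at most linear growth. So $U=U_0+U_1z$. The coefficient of $z^2$ in $U(z)U(-z)^\top=I$ gives $U_1U_1^\top=0$. Hence $U$ is a constant orthogonal matrix.

Replace $\tilde\sigma$ by $\tilde\sigma U$. This changes neither $\tilde\sigma\tilde\sigma^\top$ nor the law of $\tilde X$. Now $\mathcal R_G^q=\tilde{\mathcal R}^q_G$ on polynomials, and hence on $C_c^\infty$ by (10).

For bounded $G$ and $v\in C_c^\infty$, (7) and (8) give
$$\mathcal R^q_G(v,\dots,v)=E\big[G\,I_q((Jv)^{\otimes q})\big].$$
These multiple integrals are total in $L^2(\sigma(B))$. Taking $G=g(X_0,X_h)$, we conclude that
$$(X_0,X_h,B)\ \overset{d}{=}\ (\tilde X_0,\tilde X_h,B). \tag{15}$$

### Step 5: the coefficients

Let $\Phi(x,w)$ be the solution at time $h$ started from $x$ at time $0$ and driven by $w$. By (15), $\Phi(X_0,B)=\tilde\Phi(X_0,B)$ almost surely.

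The pair $(X_0,B|_{[0,h]})$ has full support. To see this, realise $X_{-1}$ as a function of the increments before time $-1$ and an independent variable. Shifting $B$ by $Jv$, with $v\in C_c^\infty((-1,\infty))$, leaves $X_{-1}$ unchanged and gives an equivalent law. So the support of $(X_{-1},(B-B_{-1})|_{[-1,h]})$ contains $(x_*,w)$ for some $x_*$ and every continuous $w$ vanishing at $-1$. Since $\sigma$ is invertible, the part of $w$ on $[-1,0]$ can steer $x_*$ to any point.

By continuity, $\Phi=\tilde\Phi$ everywhere.

Let $\phi_t,\tilde\phi_t$ be the semiflows of $b,\tilde b$. Let $w$ rise linearly from $0$ to $a$ on $[s-\varepsilon,s]$ and be constant elsewhere, with $0<s\le h$. The solutions stay bounded by (4), so letting $\varepsilon\to0$ gives
$$\phi_{h-s}\big(\phi_s(x)+\sigma a\big)=\tilde\phi_{h-s}\big(\tilde\phi_s(x)+\tilde\sigma a\big)\quad\text{for all }x,a.$$
Taking $s=h$ gives $\sigma=\tilde\sigma$. Taking $\sigma a=-\phi_s(x)$ then gives
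$$\phi_{h-s}(0)=\tilde\phi_{h-s}\big(\tilde\phi_s(x)-\phi_s(x)\big).$$
The map $\tilde\phi_{h-s}$ is injective, so $\tilde\phi_s(x)-\phi_s(x)$ does not depend on $x$. Differentiating at $s=0$ shows that $\tilde b-b$ is constant. Both drifts have mean zero under the common law of $X_0$ and $\tilde X_0$, so the constant is zero. ∎

## 7. Consistent estimation at a fixed step

Let $\mathcal M$ be the class of models $\theta=(H,\sigma,b)$ in which:

- $H$ lies in a compact subset of $(0,1)$;
- $\sigma$ lies in a compact set of symmetric positive definite matrices;
- $b$ satisfies (A1) with fixed constants, and $|b(0)|+\operatorname{Lip}(b)$ has a fixed bound.

With locally uniform convergence of drifts, $\mathcal M$ is compact and metrisable.

Fix continuous cylinder functions $g_j$ on $(\mathbb R^d)^{\mathbb N}$, bounded by $1$, that determine probability laws. Let $m_j(\theta)$ be the mean of $g_j$ under the stationary sampled law. Given $n$ observations at step $h$, let $\hat m_{j,n}$ be the average of $g_j$ over all available shifts, or $0$ if there are none. Let $\hat\theta_n$ minimise
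$$\sum_j2^{-j}\,|\hat m_{j,n}-m_j(\theta)|\quad\text{over }\theta\in\mathcal M.$$

**Corollary C.** Suppose the true model $\theta_0\in\mathcal M$ has $H\ne\frac12$. Then $\hat\theta_n\to\theta_0$ almost surely, for every $h>0$ and every admissible initial condition.

*Proof.* The moment bounds and the constants in Proposition 1 are uniform over $\mathcal M$, as the Lipschitz case of its proof shows. Thus $m_j$ is a uniform limit of expectations for solutions started at time $-L$. These are continuous in $\theta$, so $m_j$ is continuous and minimisers exist.

Proposition 4 with $n=2$ shows that the stationary samples are mixing. By the ergodic theorem, $\hat m_{j,n}\to m_j(\theta_0)$ for all $j$, almost surely. This event is shift-invariant, so by Proposition 1 it has probability one for every admissible start.

On this event, every limit point $\theta$ of $(\hat\theta_n)$ satisfies $m_j(\theta)=m_j(\theta_0)$ for all $j$. Theorem B gives $\theta=\theta_0$, and compactness finishes the proof. ∎
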